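\documentclass{amsart}
\usepackage{amssymb, latexsym}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\dy}{{\mathcal D}}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\begin{document}

\title{A Killip--Simon theorem with power weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $0<s<3$ we give necessary and sufficient conditions on the
spectral measure of a Jacobi matrix for $\sum n^s((a_n-1)^2+b_n^2)$ to
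be finite. There may be infinitely many eigenvalues, and the Szeg\H{o}
condition may fail. In the long-range regime $s<1$ we obtain a
geometric formula for the decay exponent in terms of local entropies,
covering numbers, and the eigenvalues with their weights.
\end{abstract}

\maketitle

\section{Introduction}
We first fix notation. Let $J$ be a bounded Jacobi matrix on
$l^2(\N)$, with diagonal entries $b_1,b_2,\ldots\in\R$ and off-diagonal
entries $a_1,a_2,\ldots>0$. Its distance from the free matrix $J_0$ is
measured by
$$v_n:=|a_n-1|+|b_n|,\qquad T_n:=\sum_{j>n}v_j^2,$$
and we write $v\in l^2_s$ if $\sum n^sv_n^2<\infty$. The spectral
measure of the vector $\delta_1$ is $d\nu=w\,dx+d\nu_{sing}$, its
orthonormal polynomials are $p_n$, and $m(z)=\int(x-z)^{-1}d\nu(x)$.

Call $d\nu$ \emph{admissible} if $\log w$ is locally integrable on
$(-2,2)$ and the spectrum off $[-2,2]$ consists of isolated eigenvalues
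$E_j$. In this case put $\Delta_j=|E_j|-2$, $\nu_j=\nu(\{E_j\})$, and
$$L_j=1+\log\frac1{\nu_j}+\sum_{i\ne j}\log^+\frac{\Delta_j}{2|E_i-E_j|},
\qquad \E_s=\sum_j\Delta_j^{(3-s)/2}L_j^s .$$

Let $\av{f}_I$ be the mean of $f$ over an interval $I$. The
\emph{entropy} on $I$ of a measure $\mu$, whose absolutely continuous
part has density $\mu'$, is
$$K(\mu,I)=\log\frac{\mu(I)}{|I|}-\av{\log\mu'}_I\ge0.$$
We abbreviate $K(I)=K(\nu,I)$ and set
$$H_r(I)=\inf_qK(q\nu,I),\qquad S_s(I)=\sum_{r\ge0}(r+1)^{s-1}H_r(I),$$
where $q\not\equiv0$ runs over the polynomials of degree at most $r$
that are nonnegative on $I$. Thus $S_s$ is an entropy version of the
squared Sobolev norm of order $s/2$, defined through polynomial
approximation.

Fix any $h>0$ and let $x_t=2\tanh(ht)$. The intervals
$W=[x_{i-1},x_{i+1}]$, $i\in\Z$, will be called \emph{Whitney
intervals}. Their lengths are comparable to their distances from
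$\{\pm2\}$. We say that $d\nu\in\V_s$ if
\begin{enumerate}
\item $d\nu$ is admissible
\item $\E_s<\infty$
\item $\sum_W|W|^{(3-s)/2}S_s(W)<\infty$.
\end{enumerate}

We can now state the main theorem.

\begin{theorem}\label{main}
Let $0<s<3$. For a bounded Jacobi matrix these conditions are
equivalent:
\begin{enumerate}
\item $\sum n^s\bigl((a_n-1)^2+b_n^2\bigr)<\infty$
\item $d\nu\in\V_s$.
\end{enumerate}
\end{theorem}

The unweighted sum was characterized by Killip and Simon \cite{KS}.
Equivalences are also known for much faster decay: a first moment
\cite{GN}, exponential decay \cite{DS}, and Ryckman's analogs of the
Baxter and strong Szeg\H{o} theorems \cite{R1,R2}, which were our
starting point. Those classes allow only finitely many eigenvalues and
no singular spectrum in $(-2,2)$. Theorem \ref{main} treats the range
in between\footnote{Denisov and Kupin \cite{DKu} obtained power decay
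of the $L^2$ tail for certain Schr\"odinger operators with singular
continuous spectrum. Theirs is a construction, not a
characterization.}, which contains the perturbations of size
$n^{-\beta}$ with $1/2<\beta\le2$. The reduction to the circle used in
\cite{R1,R2} is not available there, since stripping finitely many rows
need not remove the eigenvalues.

The discrete and continuous parts of $d\nu$ do not interact in $\V_s$.
Taking the continuous part to be a multiple of the free weight, we see
that bounded data $(E_j,\nu_j)$ with $\sum\nu_j<1$ occur for some
$v\in l^2_s$ exactly when $\E_s<\infty$. For $s=0$ the weights and
spacings of the eigenvalues are unrestricted \cite{KS}. For $s>0$ they
are both restricted.

When $s<1$ the polynomials can be eliminated. Let
$G_I=\exp\av{\log w}_I$. For $t\ge1$ define the covering number
$$c_t(I)=\min\Bigl\{\sum_i\Bigl\lceil\frac t{\log(|I|/|J_i|)}\Bigr\rceil:\
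\nu\Bigl(I\setminus\bigcup_iJ_i\Bigr)\le e^t|I|G_I\Bigr\},$$
the minimum being over finite families of intervals with
$0<|J_i|<|I|$. For $\sigma>0$ put
$$K_\sigma(I)=K(I)+\sum_{t=1,2,4,\dots}t\,c_t(I)^\sigma .$$
We have $c_t(I)=0$ for $t\ge K(I)$. For integer $t$ we also have
$c_t(I)\le3t$, as three intervals of length $|I|/e$ cover $I$. Hence
$K\le K_\sigma\le CK(1+K)^\sigma$. Let $\dy$ consist of the intervals
$I=[(i-1)2^{-l},(i+1)2^{-l}]\subseteq(-2,2)$, $i,l\in\Z$, with
$|I|\le\Delta(I):=\dist(I,\{\pm2\})$, and let
$$\G_{s,\sigma}=\sum_{I\in\dy}|I|^{1-s}\Delta(I)^{(1+s)/2}K_\sigma(I).$$

\begin{theorem}\label{geom}
Let $d\nu$ be admissible and $0<s\le1$. These conditions are
equivalent:
\begin{enumerate}
\item $v\in l^2_\sigma$ for all $0<\sigma<s$
\item $\E_\sigma+\G_{\sigma,\sigma}<\infty$ for all $0<\sigma<s$.
\end{enumerate}
More precisely, if $0<\sigma<s<\tau\le1$, then
\begin{equation}\label{sandwich}
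\E_s+\G_{s,\tau}<\infty\ \Longrightarrow\ v\in l^2_s\ \Longrightarrow\
\E_s+\G_{s,\sigma}<\infty .
\end{equation}
\end{theorem}

If $K$ is bounded on $\dy$, the two ends of \eqref{sandwich} coincide.
If moreover $\log w$ has bounded oscillation on these intervals, then
$K(I)$ is comparable to the variance of $\log w$ on $I$, and $\G$ is a
squared weighted $H^{s/2}$ seminorm of $\log w$. We do not claim
\eqref{sandwich} with $\sigma=\tau=s$ in general, and for $1\le s<3$ we
have no criterion that avoids polynomial approximation.

We rely on the following two theorems\footnote{The first is the $P_2$
sum rule of \cite{KS}. For the second see \cite[Chapters 2 and
6]{Simon}. We need its last identity only for the analytic weight
$|\varphi_n|^{-2}$; the general case is in \cite{GI}.}. Here
$w_0(x)=\frac1{2\pi}\sqrt{4-x^2}$.

\begin{theorem}[Killip--Simon]\label{KS}
$T_0<\infty$ if and only if $d\nu$ is admissible,
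$\int w_0\log w>-\infty$, and $\sum\Delta_j^{3/2}<\infty$. In that case
$$\frac12\int_{-2}^2w_0\log\frac{w_0}w+\sum_jF(E_j)
=\frac14\sum b_n^2+\frac12\sum(a_n^2-1-\log a_n^2),$$
where $F$ is a fixed function comparable to $(|E|-2)^{3/2}$ on bounded
sets.
\end{theorem}

\begin{theorem}[Szeg\H{o}]\label{Sz}
Let $d\mu=\mu'\frac{d\theta}{2\pi}+d\mu_{sing}$ be a finite measure on
$\partial\D$ with $\log\mu'\in L^1$, orthonormal polynomials
$\varphi_n$, and Verblunsky parameters $\alpha_n$. Let
$\tau_n=-\sum_{j\ge n}\log(1-|\alpha_j|^2)$. Then
$$\tau_n=\min_{\deg P\le n}\Bigl(\log\int|P|^2d\mu
-\int\log(|P|^2\mu')\frac{d\theta}{2\pi}\Bigr),$$
and the minimum is attained at the reversed polynomial $\varphi_n^*$,
which has no zeros in $\overline\D$. Moreover,
$$\frac1\pi\iint_\D|(\log\varphi_n^*)'|^2
=-\sum_{j<n}(j+1)\log(1-|\alpha_j|^2)\le\sum_{r<n}\tau_r .$$
\end{theorem}

Section 2 adapts the sum rule to our needs, Section 3 treats the
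spectrum in $(-2,2)$, and Section 4 treats the eigenvalues. The two
theorems are proved in Sections 5 and 6. Here is the plan. Write
$J^{(n)}$ for $J$ stripped of $n$ rows and columns. The sum rule
expresses $T_n$ through the reflection coefficient and the eigenvalues
of $J^{(n)}$. At distance $k^2$ from the edges, we show that the former
contributes about $k^3H_{nk}(W)$, while an eigenvalue survives the
stripping roughly when $L_j>nk$. This holds down to a scale $k$ set by
the perturbation itself. For $s<3$ the smaller scales can be absorbed
by Hardy's inequality. Theorem \ref{geom} then follows from a
Jackson-type and a Bernstein-type estimate for the entropy. Local
entropies were used to study Schur functions by Bessonov and Denisov
\cite{BD}, with Poisson means in place of our interval means.

\section{Entropy and the sum rule}
We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ if also
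$y\lesssim x$. Constants may depend on $J$, $h$, and the exponents. By
Hardy's inequality we mean that convolution with a decaying geometric
sequence is bounded on $l^p$.

For a measure $\mu$, let $\eta(\mu)$ be the positive measure
$(\mu'-1-\log\mu')dx+d\mu_{sing}$. Then
\begin{equation}\label{eta}
|I|K(\mu,I)=\min_{c>0}\eta(c\mu)(I),\qquad
|K(e^f\mu,I)-K(\mu,I)|\le2\sup_I|f|,
\end{equation}
and the minimum is attained when $c\mu(I)=|I|$. Since
$|\log t|\lesssim u+\sqrt u$ for $u=t-1-\log t$, we get
\begin{equation}\label{osc}
\bigl\langle|\log\mu'-\av{\log\mu'}_I|\bigr\rangle_I\lesssim
K(\mu,I)+K(\mu,I)^{1/2}.
\end{equation}
If $\deg q\le r$, then by considering linear factors we see
\begin{equation}\label{poly}
\log|q(z)|\le\av{\log|q|}_I+Cr\quad\text{when}\quad\dist(z,I)\le|I|.
\end{equation}
So $\log|q|$ has mean oscillation $O(r)$ on $I$. Applying \eqref{osc}
to $q\nu$ gives
\begin{equation}\label{osc2}
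o(I):=\bigl\langle|\log w-\av{\log w}_I|\bigr\rangle_I\lesssim1+r+H_r(I)
\quad\text{for all } r\ge0.
\end{equation}

\emph{Until the end of Section 4 we assume $T_0<\infty$.} Write
$z=\zeta+\zeta^{-1}$ with $|\zeta|<1$, and let $m_\pm=-\zeta^{\pm1}$.
Then $m_+$ is the $m$-function of $J_0$. Boundary values are taken from
above. Let $m^{(n)}$ and $w^{(n)}$ be the $m$-function and weight of
$J^{(n)}$, and define
$$R(f)=\frac1\zeta\,\frac{f-m_+}{f-m_-}.$$
The function $R(m^{(n)})$ is the reflection coefficient of $J^{(n)}$.
On $(-2,2)$ we put
\begin{equation}\label{en}
e_n:=-\log\bigl(1-|R(m^{(n)})|^2\bigr)
=\log\frac{w_0}{w^{(n)}}+\log\frac{|m^{(n)}-m_-|^2}{4-x^2}\ge0 .
\end{equation}
The next lemma is a form of the whole-line trace formula, used in a
related way by Deift and Killip \cite{DK}.

\begin{lemma}\label{sumrule}
Let $\hat E$ run over the zeros of $m^{(n)}-m_-$ off $[-2,2]$. These
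interlace the eigenvalues of $J^{(n)}$, and
$$T_n\asymp\int e_nw_0+\sum(|\hat E|-2)^{3/2}.$$
\end{lemma}

\begin{proof}
Let $\widetilde J$ have $m$-function $\frac12(m^{(n)}+m_+)$. Off
$[-2,2]$ it has the same eigenvalues as $J^{(n)}$, and it satisfies the
conditions of Theorem \ref{KS}. Form $\hat J$ by adding a first row and
column with $b=0$ and $a=\sqrt2$. Its $m$-function is
$-1/(m^{(n)}-m_-)$, so its eigenvalues off $[-2,2]$ are the $\hat E$.
This gives the interlacing. The difference of the sum rules for
$\hat J$ and $\widetilde J$ shows that
$$\frac12\int w_0\log\frac{|m^{(n)}-m_-|^2}{4-x^2}+\sum F(\hat E)
-\sum F\bigl(E_j(J^{(n)})\bigr)$$
is an absolute constant, and the free case shows this constant is zero.
Now add the sum rule for $J^{(n)}$ and use \eqref{en}.
\end{proof}

We will use some standard formulas (see \cite{Teschl}). We have
$m=\Phi_n(m^{(n)})$, where $\Phi_n$ is a M\"obius map whose
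coefficients are real polynomials in $z$, and
\begin{equation}\label{mobius}
\Phi_n(f)-\Phi_n(g)=\frac{f-g}{(p_n+a_np_{n-1}f)(p_n+a_np_{n-1}g)}.
\end{equation}
In particular $\Phi_n(m_+)$ is the $m$-function of the matrix $J_n$
obtained by setting $a_j=1$ and $b_j=0$ for $j>n$. Its weight is
\begin{equation}\label{wn}
w_n=\frac{w_0}{p_n^2-xa_np_np_{n-1}+a_n^2p_{n-1}^2}.
\end{equation}
The vector $u=(J-z)^{-1}\delta_1$ satisfies
\begin{equation}\label{weyl}
\im z\sum_{i>j}|u_i|^2=a_j^2|u_j|^2\im m^{(j)},
\end{equation}
and $w=a_n^2|u_n|^2w^{(n)}$ almost everywhere.

\begin{lemma}\label{crude}
For every $n$ and every Whitney interval $W$,
$$\av{e_n}_W\lesssim B_W:=|\av{\log w}_W|+\log(8/|W|).$$
\end{lemma}

\begin{proof}
Both $u_n$ and $m^{(n)}$ are Borel transforms of measures of total
variation at most one. By the weak type $(1,1)$ inequality, the means
of $\log^+|u_n|$ and $\log^+|m^{(n)}|$ on $W$ are
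$\lesssim\log(8/|W|)$. Insert $w^{(n)}=w/|a_nu_n|^2$ in \eqref{en}.
\end{proof}

\section{Connecting $d\nu$ and the reflection coefficient}
The letters $N$ and $N'$ always denote powers of two, and in the
estimates below $N\ge N_0$ for a large fixed $N_0$. The scale mentioned
in the introduction is
$$k_N=\frac1N\Bigl(\log^2N+\sum_{N'\le N}N'^{3/4}T_{N'}^{1/4}\Bigr).$$
Note that $k_N\to0$, $Nk_N\ge\log^2N$, and $T_N\le Nk_N^4$. For $s<3$,
Hardy's inequality in $l^4$ gives, uniformly in $N'$,
\begin{equation}\label{hardy}
\sum_{N\le N'}N^{1+s}k_N^4\lesssim1+\sum_{N\le N'}N^sT_N .
\end{equation}

\begin{lemma}\label{growth}
If $k_N\le k\lesssim1$, $\dist(z,\{\pm2\})\lesssim k^2$, and
$1\le j\le4N$, then
$$\bigl|\log\bigl(|p_j(z)|^2+|p_{j-1}(z)|^2\bigr)\bigr|\lesssim Nk.$$
\end{lemma}

\begin{proof}
By symmetry assume $|z-2|\lesssim k^2$. The matrix taking
$(p_{j-1},a_{j-1}p_{j-2})$ to $(p_j,a_jp_{j-1})$ has determinant one
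and equals
$\bigl(\begin{smallmatrix}2&-1\\1&0\end{smallmatrix}\bigr)+O(k^2+v_j)$.
For $N'<j\le2N'$ use the norm $|\xi_1-\xi_2|+g|\xi_1|$, where
$g=k+(T_{N'}/N')^{1/4}$. In this norm the matrix is bounded by
$1+C(g+v_j/g)$. By Cauchy--Schwarz, the $v_j$ in the block sum to at
most $N'g^2$. Returning to the Euclidean norm costs a factor
$C/g\le CN$, so the product over the block has norm at most
$CNe^{CN'g}$. Multiplying over $N'\le2N$ gives $e^{CN(k+k_N)}$. The
inverse of the product has the same norm.
\end{proof}

Call a site $n\in(2N,4N]$ \emph{good} if
$$\sum_{j>N,\ |j-n|\le r}v_j^2\le C_0\,r\,k_N^4\quad\text{for all }r\ge1.$$
By the maximal inequality we can choose $C_0$ so that at most $N/2$ of
these sites are not good. For each $N$ fix a good site
$n=n(N)\in(3N,4N]$.

\begin{lemma}\label{pert}
If $j$ is good, $|z|\lesssim1$, $z\notin\sigma(J^{(j)})$, and
$\gamma=1-|\zeta|$, then
$$|m^{(j)}(z)-m_+(z)|\lesssim\frac{k_N^2}\gamma
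\Bigl(1+\frac{k_N^2}{\dist(z,\sigma(J^{(j)}))}\Bigr).$$
If also $y=\im z>0$, the Herglotz function $\check m=-a_np_{n-1}/p_n$
obeys
$$|\check m(z)-m_+(z)|\lesssim\frac{k_N^2}\gamma\Bigl(1+\frac{k_N^2}y\Bigr)
+\frac{|\zeta|^{2N}}{\gamma y}.$$
\end{lemma}

\begin{proof}
Let $V=J^{(j)}-J_0$ and $g=(J_0-z)^{-1}\delta_1=(-\zeta^i)_{i\ge1}$.
The resolvent identity gives
$$m^{(j)}-m_+=-g^tVg+(Vg)^t(J^{(j)}-z)^{-1}Vg .$$
Summation by parts shows
$\|Vg\|^2\lesssim\sum v_{j+i}^2|\zeta|^{2i}\lesssim k_N^4/\gamma$, and
then $|g^tVg|\lesssim k_N^2/\gamma$. This proves the first bound.

Next, $\check m/a_n^2$ is the $m$-function of the top $n\times n$ block
of $J$ written in reverse order. Apply the same argument to the direct
sum of this block and $J_0$. The rows past the $N$-th are bounded and
produce the last term. Finally, $|a_n^2-1|\lesssim k_N^2$.
\end{proof}

For $W=[x_{i-1},x_{i+1}]$ we write
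$$W^\circ=[x_{i-1/2},x_{i+1/2}],\quad W^*=[x_{i-2},x_{i+2}],\quad
k=|W|^{1/2},\quad\eps=k_N/k.$$
We say $W$ is \emph{$N$-regular} if $\eps\le\eps_0$, where $\eps_0$ is
a small constant fixed in the next two proofs.

Boundary values will be estimated by Stokes' formula. Let $\chi$ be
smooth and compactly supported, and let
$\tilde\chi(x+iy)=\sum_{j\le L}\chi^{(j)}(x)(iy)^j/j!$. If $f$ is
analytic and $O(y^{-L})$ above the support of $\chi$, up to height
$y_0$, then
\begin{equation}\label{stokes}
\Bigl|\lim_{y\downarrow0}\int\chi(x)f(x+iy)dx\Bigr|\le
\int|\tilde\chi f|(x+iy_0)dx+
\int_0^{y_0}\!\!\int|\chi^{(L+1)}|\frac{y^L}{L!}|f|\,dx\,dy .
\end{equation}

\begin{lemma}\label{weak}
Let $W$ be $N$-regular. Let $\chi$ be real, smooth, and supported in
the interior of $W^*$, with $|\chi^{(j)}|\lesssim|W|^{-j}$ for $j\le5$.
Then
$$\int\chi\frac{d\nu}{w_n}=\int\chi+O(\eps^4|W|),\qquad
\int\chi\log\frac{w_n}w=\int\chi e_n+O(\eps^4|W|).$$
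\end{lemma}

\begin{proof}
Let $\rho=R(m^{(n)})R(\check m)$. By \eqref{mobius},
$\rho=(m-\Phi_n(m_+))/(m-\Phi_n(m_-))$. This gives the following analog
of Khrushchev's formula \cite{Kh}:
$$\frac{1+\rho}{1-\rho}=\frac{2m-\Phi_n(m_+)-\Phi_n(m_-)}
{\Phi_n(m_+)-\Phi_n(m_-)}.$$
The functions $\Phi_n(m_\pm)$ continue analytically across $(-2,2)$,
where they are complex conjugates and differ by $2\pi iw_n$. So the
boundary distribution of $\re\frac{1+\rho}{1-\rho}$ is $d\nu/w_n$. Since
$|R(\check m)|=1$ on $(-2,2)$, we also get
$\log(w_n/w)=e_n+2\log|1-\rho|$ almost everywhere.

Now let $z=x+itk^2$ with $x\in W^*$ and $0<t\le1$. There
$$\gamma\asymp tk,\qquad\pm\im m_\pm\asymp k,\qquad
|m_--\overline{m_+}|\lesssim tk.$$
Let $f$ be $m^{(n)}$ or $\check m$. If $t\ge\eps$, then
$|\zeta|^{2N}\le e^{-c\log^2N}$, so Lemma \ref{pert} gives
\begin{equation}\label{close}
|f-m_+|\lesssim k\eps^2/t,\qquad|R(f)|\lesssim\eps^2/t .
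\end{equation}
If $t<\eps$, compare $z$ with $x+i\eps k^2$. By \eqref{close} and the
Schwarz--Pick lemma, the hyperbolic distance from $f(z)$ to $m_+(z)$ is
at most $\log(\eps/t)+C$. Hence, for small $\eps_0$,
$$|R(f)|\le(1+Ct)\Bigl|\frac{f-m_+}{f-\overline{m_+}}\Bigr|
\le(1+Ct)(1-ct/\eps)\le1-c't/\eps .$$
In both cases $|\rho|<1$ and $|\rho|/(1-|\rho|)\lesssim(\eps/t)^4$. This
bounds both $\rho/(1-\rho)$ and $\log(1-\rho)$. The latter has bounded
imaginary part, so it tends to its boundary function locally in $L^1$.
Apply \eqref{stokes} to these two functions, with $L=4$ and $y_0=k^2$.
\end{proof}

\begin{proposition}\label{local}
There are constants $c_*,C_*>0$ such that the following hold for every
$N$-regular $W$, with $n=n(N)$.
\begin{enumerate}
\item $H_r(W)\lesssim\av{e_n}_{W^*}+\eps^4$ if $r\ge C_*Nk$. Also
$K(W)\lesssim Nk$.
\item $\av{e_n}_{W^\circ}\lesssim H_r(W)+\eps^4$ if $r+B_W\le c_*Nk$.
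\end{enumerate}
\end{proposition}

\begin{proof}
Note that $Nk\ge\eps^{-1}\log^2N$. So a factor $e^{-cNk}$ absorbs any
power of $1/k$ and is $O(\eps^4)$.

(1) Add the two formulas of Lemma \ref{weak}, with $\chi\ge0$ equal to
one on $W$. By \eqref{eta},
\begin{equation}\label{Kwn}
K(\nu/w_n,W)\lesssim\av{e_n}_{W^*}+\eps^4 .
\end{equation}
By \eqref{wn} and Lemma \ref{growth}, $|\log w_n|\lesssim Nk$ on $W$.
Also $1/w_n$ is analytic and bounded by $e^{CNk}$ in an ellipse of
fixed shape with foci at the ends of $W$. Truncating its Chebyshev
series at degree $r\ge C_*Nk$ gives a polynomial $q$ with
$|qw_n-1|\le e^{-Nk}$ on $W$. The bound on $H_r$ now follows from
\eqref{eta}. Lemma \ref{sumrule} gives
$k^3\av{e_n}_{W^*}\lesssim T_N\le Nk^4$, so \eqref{eta} and \eqref{Kwn}
also give $K(W)\lesssim Nk$.

(2) Let $q\ge0$ on $W$ have degree at most $r$, and normalize it by
$\int_Wq\,d\nu=|W|$. Then $\av{\log q}_W\le-\av{\log w}_W$. By
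\eqref{poly}, $|q|\le e^{Cc_*Nk}$ within distance $|W|$ of $W$.

For an integer $L\ge1$, take $0\le\chi\le1$ supported in $W$ and equal
to one on $W^\circ$, obeying the bounds in Lemma \ref{weak} and also
$$|\chi^{(j)}|\le(C_1L/|W|)^j\quad\text{for}\quad j\le L+1 .$$
One gets such a function by convolving a fixed bump with $L+1$
normalized indicators of intervals of length $c|W|/L$. We may assume
$C_1\ge1$. Put $t_0=e^{-2}/C_1$ and require $\eps_0\le t_0$.

Let $z=x+it_0k^2$ with $x\in W$. At every good site $j$, Lemma
\ref{pert} gives $\im m^{(j)}\lesssim k$. So by \eqref{weyl},
$$\sum_{i\ge j}|u_i|^2\ge(1+ck)\sum_{i>j}|u_i|^2 .$$
At least $N/2$ good sites lie below $n$, and $J-J_n$ is supported on
the sites above $n$. The resolvent identity therefore gives
$|m-\Phi_n(m_+)|\le e^{-c_1Nk}$ at $z$.

Apply \eqref{stokes} to $q\,(m-\Phi_n(m_+))$ with $y_0=t_0k^2$ and
$L=\lfloor c_1Nk/2\rfloor$. In the first term $|\tilde\chi|\le e^L$. In
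the second term $|m-\Phi_n(m_+)|\le2/y$ and
$|\chi^{(L+1)}|y^L/L!\le C_1L|W|^{-1}(y/ey_0)^L$. If $c_*$ is small we
obtain
$$\Bigl|\int\chi q\,(w_ndx-d\nu)\Bigr|\lesssim e^{-cNk}|W|\lesssim\eps^4|W| .$$
Since $\log(qw_n)\le qw_n-1$, it follows that
$$\int\chi\log\frac{w_n}w\le\int\chi\,d\eta(q\nu)+C\eps^4|W|
\le|W|\bigl(K(q\nu,W)+C\eps^4\bigr).$$
Use Lemma \ref{weak} and take the infimum over $q$.
\end{proof}

\section{Eigenvalues and their weights}
In this section $k\in\{1,\frac12,\frac14,\dots\}$. Let
$M(k)=\#\{j:\Delta_j\ge k^2\}$, and let $M_n(k)$ be the same count for
$J^{(n)}$. By Theorem \ref{KS},
\begin{equation}\label{LT}
\sum_kk^3M_n(k)\lesssim T_n .
\end{equation}
The normalized eigenvectors of $J$ are
$\psi_j=\sqrt{\nu_j}\,(p_{l-1}(E_j))_{l\ge1}$. In the proofs we treat
the eigenvalues above $2$. Those below $-2$ are handled by symmetry.

\begin{proposition}\label{eigA}
Let $k\ge k_N$. The number of $j$ with $k^2\le\Delta_j<4k^2$ is
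$\lesssim Nk$, and all but $3M_N(k/2)$ of them satisfy
$L_j\lesssim Nk$.
\end{proposition}

\begin{proof}
Let $X=\{i:k^2/2\le E_i-2\le6k^2\}$. This set contains the indices $j$
in question and every $i$ that contributes to their $L_j$. Let $r$ be
the number of eigenvalues of $J^{(N)}$ in $[2+k^2/4,\infty)$. By
\eqref{LT}, $r\lesssim Nk$, so we may assume $|X|>r$.

Let $f$ be a unit vector in the span of $\{\psi_i\}_{i\in X}$, and
write $f=f_1+f_2$ with $f_1$ its restriction to $[1,N]$. If $f_2$ is
orthogonal to the $r$ eigenvectors just counted, then
$$2+k^2/2\le\langle Jf,f\rangle\le2+k^2/4+C\|f_1\| .$$
So the matrix $A=(\psi_i(l))_{i\in X,\,l\le N}$ has $|X|-r$ singular
values $\gtrsim k^2$. Let $U$ be the matrix of the corresponding left
singular vectors. By the Cauchy--Binet formula, some set $X'$ of
$|X|-r$ rows of $U$ has determinant at least $2^{-|X|/2}$ in modulus.
This square submatrix is a contraction, so its inverse has norm at most
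$2^{|X|/2}$. Thus for each $j\in X'$ there is $\xi\in\R^N$ with
$\|\xi\|\lesssim2^{|X|/2}k^{-2}$ and $(A\xi)_i=\delta_{ij}$ for
$i\in X'$.

The polynomial $P=\sum\xi_lp_{l-1}$ equals $\nu_j^{-1/2}$ at $E_j$ and
vanishes at the other $E_i$ with $i\in X'$. By Lemma \ref{growth},
$|P|\le2^{|X|/2}e^{CNk}$ on the disc $|z-2|\le20k^2$. Divide by these
zeros and use the maximum principle. With
$\lambda_{ij}=\log(14k^2/|E_i-E_j|)\ge\log2$, we find
\begin{equation}\label{repel}
\frac12\log\frac1{\nu_j}+\sum_{i\in X'\setminus\{j\}}\lambda_{ij}
\le CNk+\frac{|X|}2\log2,\qquad j\in X'.
\end{equation}
The left side is at least $(|X|-r-1)\log2$. So $|X|\lesssim Nk$, and
the right side is $\lesssim Nk$.

It remains to account for the $r$ indices $i\in X\setminus X'$. For
each, choose $i'\in X'$ with $E_{i'}$ closest to $E_i$. If
$j\in X'\setminus\{i'\}$, then $\lambda_{ij}\le\lambda_{i'j}+\log2$. By
\eqref{repel} at $i'$, the sum of $\lambda_{ij}$ over these $j$ is at
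most $CNk$. Discard all the indices $i$ and $i'$. Of the remaining $j$,
at most $r$ can have $\sum_{i\in X\setminus X'}\lambda_{ij}>CNk$. For
the others \eqref{repel} gives $L_j\lesssim Nk$.
\end{proof}

\begin{proposition}\label{eigB}
There is $c_2>0$ such that for all $k$ and all $n>3N$,
$$M_n(2k)\le\#\bigl\{j:\Delta_j\ge k^2,\ L_j+M(k/2)+\log(2/k)>c_2Nk\bigr\}.$$
\end{proposition}

\begin{proof}
Write $M=M(k/2)$. By the min-max principle $M_n(2k)\le M(k)$, so we may
assume $M+\log(2/k)\le c_2Nk$. Let $b=2+k^2/4$, and define a polynomial
of degree $1/k-1$ by
$$D(b\cos\theta)=\Bigl(\frac{k\sin(\theta/2k)}{\sin(\theta/2)}\Bigr)^2.$$
On $[-b,b]$ we have $0\le D\le1$ and $(b-x)D(x)\lesssim k^2$, while
$D\ge1$ on $[b,\infty)$.

Suppose $E_j\ge2+k^2$ and $L_j\le c_2Nk$. Let $P$ be the product of the
Chebyshev polynomial $\cos(N\arccos(x/b))$ and the factors
$$\frac{x-E_i}{E_j-E_i}D(x),\qquad i\ne j,\quad|E_i|>b .$$
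On $[-b,b]$ each of these factors is bounded by
$C(1+\Delta_j/|E_i-E_j|)$. Hence $|P|\le C^Me^{L_j}$ on
$\sigma(J)\setminus\{E_j\}$, while $P(E_j)\ge\frac12e^{cNk}$. Also
$\deg P\le2N$, so $P(J)\delta_1$ vanishes beyond the site $n$. Its
component along $\psi_j$ is $\sqrt{\nu_j}P(E_j)\psi_j$. If $c_2$ is
small, the part of $\psi_j$ beyond $n$ therefore has norm at most
$$2\nu_j^{-1/2}C^Me^{L_j}e^{-cNk}\le e^{-cNk/2}.$$

Now let $f$ be a unit vector supported beyond $n$ and orthogonal to
every $\psi_j$ with $E_j\ge2+k^2$ and $L_j>c_2Nk$. For small $c_2$,
$$\langle Jf,f\rangle\le2+k^2+\|J\|Me^{-cNk}<2+4k^2 .$$
The min-max principle finishes the proof.
\end{proof}

\begin{lemma}\label{tail}
For $n=n(N)$ we have
$T_n\lesssim\int e_nw_0+\sum_kk^3M_n(2k)+k_N^3$.
\end{lemma}

\begin{proof}
The middle term dominates $\sum(|E_j(J^{(n)})|-2)^{3/2}$. By Lemma
\ref{sumrule} and the interlacing, we need only bound the largest zero
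$\hat E=2+g^2$. If $g^2\le2(\max\sigma(J^{(n)})-2)$, the middle term
controls it. Otherwise $\dist(\hat E,\sigma(J^{(n)}))\ge g^2/2$. At
$\hat E$ we have $\gamma\asymp g$ and
$|m^{(n)}-m_+|=|m_--m_+|\ge2g$. Lemma \ref{pert} then gives
$g^2\lesssim k_N^2(1+k_N^2/g^2)$, so $g\lesssim k_N$.
\end{proof}

\section{Proof of Theorem \ref{main}}
Observe that $v\in l^2_s$ if and only if $\sum_NN^sT_N<\infty$. In sums
over $W$ we keep the notation $k=|W|^{1/2}$. Boundedly many of these
numbers lie in each dyadic range.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $v\in l^2_s$. Then $d\nu$ is admissible by Theorem \ref{KS},
and $\sum N^{1+s}k_N^4<\infty$ by \eqref{hardy}. Let $N(k)$ be the
least $N\ge N_0$ such that $k_{N'}\le\eps_0k$ for all $N'\ge N$. If
$N(k)>N_0$, then $\eps_0k<k_{N(k)/2}$. So, summing over either the
dyadic or the Whitney values of $k$,
\begin{equation}\label{Nk}
\sum_kk^{3-s}\bigl(kN(k)\bigr)^{1+s}=\sum_kk^4N(k)^{1+s}
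\lesssim1+\sum_NN^{1+s}k_N^4<\infty .
\end{equation}
Since $H_r(W)$ decreases in $r$ from $H_0(W)=K(W)$, Propositions
\ref{local}(1) and \ref{eigA} give
\begin{align*}
S_s(W)&\lesssim\bigl(kN(k)\bigr)^{1+s}+\sum_{N\ge N(k)}(Nk)^s
\bigl(\av{e_{n(N)}}_{W^*}+(k_N/k)^4\bigr),\\
\sum_{k^2\le\Delta_j<4k^2}L_j^s&\lesssim\bigl(kN(k)\bigr)^{1+s}
+\sum_{N\ge N(k)}(Nk)^sM_N(k/2).
\end{align*}
Multiply by $k^{3-s}$ and sum. The first terms converge by \eqref{Nk}.
By Lemma \ref{sumrule} and \eqref{LT}, the others are bounded by a
multiple of $\sum N^s(T_N+k_N^3)$, which is finite because
$k_N^3\le Nk_N^4$. Only finitely many $j$ have $\Delta_j\ge4$. Hence
$d\nu\in\V_s$.

For the converse, let $d\nu\in\V_s$. We first claim
\begin{equation}\label{apriori}
\sum_Wk^{3-s}B_W^{1+s}<\infty,\qquad\sum_kk^{3-s}M(k)^{1+s}<\infty .
\end{equation}
By \eqref{osc2}, $H_r(W)\gtrsim o(W)$ whenever $1+r\le c\,o(W)$. So
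$o(W)^{1+s}\lesssim1+S_s(W)$. Consecutive Whitney intervals overlap in
a fixed proportion, so $|B_W-B_{W'}|\lesssim1+o(W)+o(W')$ for such a
pair. Hardy's inequality gives the first claim. For the second, cut the
set $k^2\le|E|-2<4k^2$ into $48$ intervals of length $k^2/8$. If one of
them holds $r$ eigenvalues, each of these has $L_j\ge r$. Thus the
number of eigenvalues in the set, raised to the power $1+s$, is bounded
by a multiple of the sum of their $L_j^s$. Hardy's inequality gives the
second claim.

In particular $\int w_0|\log w|\lesssim\sum k^3(B_W+o(W))<\infty$. Also
$\sum\Delta_j^{3/2}\lesssim\E_s$. So $T_0<\infty$ by Theorem \ref{KS},
and Sections 2--4 apply.

We now estimate the terms in Lemma \ref{tail}. By Proposition
\ref{eigB} and \eqref{apriori},
$$\sum_NN^s\sum_kk^3M_{n(N)}(2k)\lesssim\sum_kk^{3-s}
\sum_{\Delta_j\ge k^2}\bigl(L_j+M(k/2)+\log(2/k)\bigr)^s<\infty .$$
Next, $\int e_nw_0\lesssim\sum_Wk^3\av{e_n}_{W^\circ}$. Fix
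$0<\beta\le c_*/2$ and sort the Whitney intervals as follows.

\underline{Case 1}: $B_W>\beta Nk$. We use Lemma \ref{crude}. After
multiplying by $N^s$ and summing in $N$, these intervals contribute
$\lesssim\beta^{-s}\sum k^{3-s}B_W^{1+s}<\infty$.

\underline{Case 2}: $B_W\le\beta Nk$ and $W$ is not $N$-regular. By
Lemma \ref{crude}, for each $N$ these intervals contribute
$\lesssim\beta N\sum_{k<k_N/\eps_0}k^4\lesssim\beta Nk_N^4$.

\underline{Case 3}: $B_W\le\beta Nk$ and $W$ is $N$-regular. We use
Proposition \ref{local}(2) with $r=\lfloor c_*Nk/2\rfloor$. After
multiplying by $N^s$ and summing in $N$, the terms $k^3H_r(W)$
contribute $\lesssim\sum k^{3-s}S_s(W)<\infty$. For each $N$ the terms
$k^3\eps^4$ contribute $\lesssim k_N^3$.

Since $k_N^3\le Nk_N^4/\log^2N$, we have shown
$$T_{4N}\le Y_N+C\bigl(\beta+\log^{-2}N\bigr)Nk_N^4,
\qquad\sum_NN^sY_N<\infty,$$
with $C$ independent of $\beta$. Multiply by $(4N)^s$ and sum over
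$N_1\le N\le N'$. If $\beta$ is small and $N_1$ is large, \eqref{hardy}
yields
$$\sum_{N\le N'}N^sT_N\le C'+\frac12\sum_{N\le N'}N^sT_N,$$
where $C'$ does not depend on $N'$. Hence $v\in l^2_s$.
\end{proof}

\section{Proof of Theorem \ref{geom}}
It remains to compare $S_s$ with sums of the $K_\sigma$. These
quantities are unchanged by affine changes of variable and by
multiplying $\nu$ by a constant. Throughout, $d\nu$ is admissible and
$0<\sigma<s<\tau\le1$. We write $aW$ for the concentric dilate of $W$.
The first proof uses a product construction in the spirit of the fast
decreasing polynomials of Ivanov and Totik \cite{IT}.

\begin{proposition}\label{jackson}
If $h$ is small, then every Whitney interval satisfies
$$S_s(W)\lesssim1+\sum_{I\in\dy,\ I\subseteq40W}
\bigl(|I|/|W|\bigr)^{1-s}K_\tau(I).$$
\end{proposition}

\begin{proof}
Rescale so that $|W|=1/2$. Let $n$ be a power of two and $x\in2W$. For
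$0\le j\le\log_2n$ put
$$r_j=2^j/n,\qquad B_j=[x-r_j,x+r_j],\qquad\Omega_j=B_j\setminus B_{j-1},$$
with $\Omega_0=B_0$. Choose $I_j\in\dy$ containing $B_j$, with
$4r_j\le|I_j|<8r_j$. This is possible for small $h$, and
$I_j\subseteq40W$. Let $d_j=(2^j-1)/(1+j)^2$. Below, $t$ runs over
$1,2,4,\dots$, and $t_j$ is the least such number for which
$$\pi_j:=\sum_{t\ge t_j}c_t(I_j)\le d_j .$$
Then $\pi_0=0$ and $\pi_j\lesssim K(I_j)$. Let $Y=\sum_j(t_j-1)$.

\underline{Step 1}: \emph{Zeros on the heavy set.} For each $t\ge t_j$
take a family realizing $c_t(I_j)$, with union $U_t$. Choose a point of
$I_j$ in each of its intervals, repeated as many times as that interval
contributes to $c_t(I_j)$. This gives $\pi_j$ points $y_i$. The
polynomial $\Pi_j(y)=\prod_i(y-y_i)^2/|I_j|^2$ is at most one on $I_j$
and at most $e^{-2t}$ on $I_j\cap U_t$. At most $\pi_j$ of the $U_t$
are nonempty. Covering $I_j$ by $I_j\setminus U_{t_j}$ and the sets
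$U_t\setminus U_{2t}$, we find
\begin{equation}\label{Pi}
\int_{I_j}\Pi_j\,d\nu\le(e^{t_j}+\pi_j)|I_j|G_{I_j}.
\end{equation}
Since $\av{\log\Pi_j}_{I_j}\ge-C\pi_j$, it follows from \eqref{osc2}
that $o(I_j)\lesssim t_j+\pi_j$. Normalize $\nu$ by
$\av{\log w}_{B_0}=0$. Comparing consecutive means gives
\begin{equation}\label{drift}
\av{|\log w|}_{I_j}\lesssim\sum_{i\le j}(t_i+\pi_i)
\le j+1+Y+\sum_{i\le j}\pi_i .
\end{equation}

\underline{Step 2}: \emph{A polynomial peaking at $x$.} For odd $d$,
the polynomial $\Lambda_d(y)=\sin(d\arcsin y)/(dy)$ has degree $d-1$
and is bounded by $\min(1,1/(d|y|))$ on $[-1,1]$. With $d=4/r_j+1$ and
a large integer $A'$, define
$$P_j(y)=\Lambda_d(y-x)^{2A'\pi_j}\prod_{|y_i-x|\ge r_j/4}
\Bigl[\Bigl(1-\frac{(y-x)^2}{(y_i-x)^2}\Bigr)\Lambda_d(y-x)^2\Bigr]^2 .$$
Let $P=\prod_jP_j$. Then $\deg P\lesssim\sum d_j/r_j\lesssim n$. From
now on $|y-x|\le1$. Each bracket is bounded by one, so $0\le P\le1$. On
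$\Omega_j$ the product of the squared brackets is at most
$C^{\pi_j}\Pi_j$, and outside $B_{j-1}$ we have $|\Lambda_d(y-x)|\le1/2$.
So if $A'$ is a large absolute constant, \eqref{Pi} and \eqref{drift}
give
\begin{equation}\label{mass}
\int_{\Omega_j}P\,d\nu\le r_je^{C(j+1+Y)} .
\end{equation}

Let $\chi_x(y)$ be the multiple of $\Lambda_{2n+1}(y-x)^{2A}$ with
integral one over $|y-x|\le1$. Fix the integer $A$ so large that
$\chi_x\lesssim r_j^{-1}4^{-j}e^{-Cj}$ on $\Omega_j$, where $C$ exceeds
the absolute constants in \eqref{mass} and in \eqref{small} below.

The polynomial $P_j$ is a product of $O(\pi_j)$ factors $g$, each equal
to $\Lambda_d(y-x)^2$ or to a squared bracket. For $|y-x|\le cr_j$ we
have $-\log g\lesssim(y-x)^2/r_j^2$. For $cr_j\le r\le1$ the mean of
$-\log g$ over $|y-x|\le r$ is $\lesssim\log(2+r/r_j)$. Therefore
\begin{equation}\label{logP}
-\int\chi_x\log P\lesssim\sum_j2^{-j}\pi_j .
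\end{equation}

\underline{Step 3}: \emph{The local estimate.} We claim
\begin{equation}\label{claim}
\min_{c>0}\int\chi_x\,d\eta(cP\nu)\lesssim Y+\sum_j2^{-j}K(I_j).
\end{equation}
The left side equals $\log\int\chi_xP\,d\nu-\int\chi_x\log(Pw)$. If
$Y\ge1$, the claim follows from \eqref{drift}, \eqref{mass}, and
\eqref{logP}.

If $Y=0$, take $c=1$. Let $j_0$ be the first index with $K(I_{j_0})>1$,
or $\infty$ if there is none. For $j<j_0$, \eqref{osc} shows that
$l_j=\av{\log w}_{I_j}$ obeys $|l_j|\lesssim\sum_{i\le j}K(I_i)^{1/2}$.
Hence
\begin{equation}\label{small}
\eta(\nu)(I_j)=|I_j|\bigl(e^{l_j+K(I_j)}-1-l_j\bigr)\lesssim
r_je^{Cj}\sum_{i\le j}K(I_i).
\end{equation}
On these $\Omega_j$ use $\eta(P\nu)\le\eta(\nu)-\log P\,dy$. For
$j\ge j_0$ use $\eta(P\nu)\le P\nu+(|\log w|-\log P)dy$. Apart from the
term \eqref{logP}, the sets with $j\ge j_0$ contribute
$\lesssim2^{-j_0}+\sum2^{-j}\pi_j$, by \eqref{drift} and \eqref{mass}.
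This proves \eqref{claim}.

\underline{Step 4}: \emph{Averaging in $x$.} Undo the normalization of
$\nu$, and let $Q_x$ be the multiple of $P$ attaining the minimum in
\eqref{claim}. We may arrange that the choices of $I_j$ and $y_i$ are
piecewise constant in $x$. Put
$$q=\int_{2W}\chi_xQ_x\,dx,\qquad Z=\int_{2W}\chi_x\,dx .$$
Then $q$ is a polynomial of degree at most $Cn$, $q\ge0$ on $W$, and
$|\log Z|\lesssim n^{-2}$ on $W$. By convexity,
$Z\,\eta(q\nu/Z)\le\int_{2W}\chi_x\,\eta(Q_x\nu)\,dx$ on $W$. So
\eqref{eta} and \eqref{claim} give
$$H_{Cn}(W)\lesssim n^{-2}+\int_{2W}\sum_j
\bigl(2^{-j}K(I_j)+t_j-1\bigr)dx .$$

Multiply by $n^s$ and sum over the powers of two. A given $I$ occurs as
$I_j$ only when $n\asymp2^j/|I|$ and $x\in I$. Let
$\Gamma_t=\sum_{t'\ge t}c_{t'}(I)$, the sum being over powers of two.
Then $t_j-1$ is the sum of those $t$ with $\Gamma_t>d_j$. So the
contribution of $I$ is at most a multiple of
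$$|I|^{1-s}\Bigl(K(I)+\sum_tt\sum_{j:\,d_j<\Gamma_t}2^{js}\Bigr)
\lesssim|I|^{1-s}\Bigl(K(I)+\sum_tt\,\Gamma_t^\tau\Bigr)
\lesssim|I|^{1-s}K_\tau(I),$$
where we used $s<\tau\le1$. For $r\le C$ we have
$H_r(W)\le K(W)\lesssim K(I)$ by \eqref{eta}, for any $I\supseteq W$ of
comparable length.
\end{proof}

The opposite estimate rests on the strong Szeg\H{o} identity.

\begin{proposition}\label{bernstein}
Let $W=[x_{i-1},x_{i+1}]$ and $W'=[x_{i-3/4},x_{i+3/4}]$. Then
$$\sum_{I\in\dy,\ I\subseteq W'}\bigl(|I|/|W|\bigr)^{1-s}K_\sigma(I)
\lesssim1+S_s(W).$$
\end{proposition}

\begin{proof}
\underline{Step 1}: \emph{Passing to the circle.} Assume
$S_s(W)<\infty$. Choose polynomials $q_r\ge0$ on $W$, of degree at most
$r$, with $\eta(q_r\nu)(W)\le|W|(H_r(W)+2^{-r})$. Let
$\lambda=\sum(r+1)^{s-1}\eta(q_r\nu)$. By averaging over
$a\in[x_{i-1},x_{i-7/8}]$ and $b\in[x_{i+7/8},x_{i+1}]$, we find $a,b$
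with
$$\int_{(a,b)}\frac{d\lambda(x)}{\sqrt{(x-a)(b-x)}}\lesssim1+S_s(W).$$
Rescale so that $(a,b)=(-1,1)$. Let $\mu$ be the even measure on
$\partial\D$ whose image under $x=\cos\theta$ is
$d\nu/(\pi\sqrt{1-x^2})$, restricted to $(-1,1)$. Then
$\mu'=w(\cos\theta)$. The term $r=0$ of $\lambda$ shows that $\mu$ is
finite and $\log\mu'\in L^1$. By the Fej\'er--Riesz theorem, each $q_r$
is a competitor in Theorem \ref{Sz}. Since $s<1$, the decreasing
sequence $\bar\tau_n=(n+1)^{-1}\sum_{r\le n}\tau_r$ obeys
\begin{equation}\label{taubar}
\sum_n(n+1)^{s-1}\bar\tau_n\lesssim\sum_r(r+1)^{s-1}\tau_r\lesssim1+S_s(W).
\end{equation}

Let $Q_n(\cos\theta)=|\varphi_n^*(e^{i\theta})|^2$ and
$f(\theta)=\frac d{d\theta}\log\varphi_n^*(e^{i\theta})$. An interval
$I\subseteq W'$ corresponds to an interval $\tilde I\subseteq(0,\pi)$
of length $\ell\asymp|I|$. Let $D_n(I)$ be the area integral of $|f|^2$
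over the upper half-disc of radius $10\ell$ centered at the midpoint of
$\tilde I$. Let $X_n(I)=\eta(Q_n\nu)(I)/|I|$. Summing over the
$I\in\dy$ of one fixed length, Theorem \ref{Sz} gives
\begin{equation}\label{XD}
\sum|I|X_n(I)\lesssim\bar\tau_n,\qquad\sum D_n(I)\lesssim n\bar\tau_n .
\end{equation}

\underline{Step 2}: \emph{The zeros near $I$.} Fix $I$ and $n$, and
write $X=X_n(I)$, $D=D_n(I)$, and $\Theta=n\ell+\sqrt D$. Rescale
$\theta$ so that $\tilde I=[-\frac12,\frac12]$. The zeros $\theta_j$ of
the entire function $\varphi_n^*(e^{i\theta})$ lie in the lower
half-plane. The partial fraction expansion of the cotangent gives
$f'=-\sum(\theta-\theta_j)^{-2}$ and
\begin{equation}\label{poisson}
\sum_j\frac{\im(\theta-\theta_j)}{|\theta-\theta_j|^2}\le
\frac{n\ell}2+|f(\theta)|,\qquad\im\theta>0 .
\end{equation}
Let $Z=\{j:|\theta_j|\le2\}$. The mean value property gives
$|f(i)|\lesssim\sqrt D$. So \eqref{poisson} at $\theta=i$ shows
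$|Z|\lesssim\Theta$ and $\sum_{j\notin Z}|\theta_j|^{-2}\lesssim\Theta$.
Hence $f-\sum_Z(\theta-\theta_j)^{-1}=O(\Theta)$ for $|\theta|\le1$,
and
\begin{equation}\label{factor}
\log Q_n=\text{const}+2\sum_{j\in Z}\log|\theta-\theta_j|+O(\Theta)
\quad\text{on }\tilde I .
\end{equation}

For $j\in Z$ let
$U_j=\sum_{l\in Z}\log(4/|\bar\theta_j-\theta_l|)$. The $j$-th and
$l$-th terms of \eqref{poisson} are both $\gtrsim1/\im\theta$ on the
set
$$|\re(\theta-\theta_j)|\le\im\theta,\qquad
|\bar\theta_j-\theta_l|\le\im\theta\le4 .$$
Squaring \eqref{poisson} and integrating over the half-disc therefore
gives $\sum U_j\lesssim\Theta^2$.

Let $p\ge1$ be an integer. For a suitable $C$, the set $Z_1$ of
$j\in Z$ with $U_j>C\Theta^2/p$ has fewer than $p$ elements. Given a
real $\theta$, choose $j\in Z\setminus Z_1$ with $\theta_j$ closest to
it. Then $|\bar\theta_j-\theta_l|\le2|\theta-\theta_l|$ for all
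$l\in Z\setminus Z_1$, so
$$\sum_{l\in Z\setminus Z_1}\log\frac1{|\theta-\theta_l|}\le U_j\le C\Theta^2/p .$$
For $j\in Z_1$, let $y_j\in I$ correspond to the point of $\tilde I$
nearest $\theta_j$, and let $\Pi(x)=\prod_{Z_1}(x-y_j)^2/|I|^2$. By
\eqref{factor}, on $I$ we have
$$\log\Pi\le\log Q_n-\av{\log Q_n}_I+C(\Theta+\Theta^2/p).$$
As $K(Q_n\nu,I)\le X$, we conclude
\begin{equation}\label{lemn}
\int_I\Pi\,d\nu\le|I|G_I\exp\bigl(X+C\Theta+C\Theta^2/p\bigr).
\end{equation}

\underline{Step 3}: \emph{The entropy.} Take
$n=\lfloor c/|I|\rfloor$ with $c$ small. We claim
\begin{equation}\label{Kbound}
K(I)\lesssim X_n(I)+D_n(I).
\end{equation}
If $D\ge c^2$, this is \eqref{lemn} with $p=1$, for then $\Pi=1$. If
$D<c^2$, then $Z$ is empty, so $\log Q_n$ has bounded oscillation on
$I$. Its variance there is $\lesssim D$, by the trace and Poincar\'e
inequalities on the half-disc. Now \eqref{Kbound} follows from
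\eqref{eta}, since $\eta(e^g\mu)\lesssim\eta(\mu)+g^2dx$ for any
measure $\mu$ when $|g|\lesssim1$.

\underline{Step 4}: \emph{The covering numbers.} Take
$n=\lceil p/|I|\rceil$, so that $\Theta+\Theta^2/p\lesssim p+D/p$.
Suppose $t\ge C(p+X+D/p)$ with $C$ large. By \eqref{lemn}, the subset
of $I$ where $\Pi>e^{-t/2}$ has measure at most $e^t|I|G_I$.

We cover the rest of $I$ as in Cartan's lemma. Let
$\kappa=\sum_{l\le p}1/l$ and $\varrho_l=|I|e^{-t/(5l\kappa)}$. If
$\Pi(x)\le e^{-t/2}$, then for some $l\ge1$ the interval
$(x-\varrho_l,x+\varrho_l)$ contains at least $l$ of the $y_j$.
Otherwise we would have $\sum_j\log(|I|/|x-y_j|)\le t/5$. Choose a
finite subcover by such intervals, with overlap at most two. Their
indices $l$ sum to at most $2p$. Halving each interval, we get
$$c_t(I)\le\sum2\lceil5l\kappa\rceil\lesssim p\log2p .$$
The same bound is trivial for $t\lesssim p$, since $c_t(I)\le3t$. So
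$c_t(I)>Cp\log2p$ forces $t\lesssim X+D/p$. Letting $p$ run over the
powers of two, we obtain
$$K_\sigma(I)\lesssim K(I)+\sum_p(p\log2p)^\sigma
\bigl(X_n(I)+D_n(I)/p\bigr),\qquad n=\lceil p/|I|\rceil .$$

Multiply by $|I|^{1-s}$. Sum first over the intervals of one length,
using \eqref{XD}, and then over the lengths, using \eqref{taubar}. By
\eqref{Kbound} the term $K(I)$ contributes $\lesssim1+S_s(W)$. The term
with index $p$ contributes
$\lesssim(p\log2p)^\sigma p^{-s}(1+S_s(W))$, which is summable because
$\sigma<s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Theorem \ref{main} holds for every $h$. In both propositions,
$$|W|^{(3-s)/2}\bigl(|I|/|W|\bigr)^{1-s}\asymp|I|^{1-s}\Delta(I)^{(1+s)/2}.$$
For small $h$ the intervals $40W$ have bounded overlap, so Proposition
\ref{jackson} and Theorem \ref{main} give the first implication in
\eqref{sandwich}. For large $h$ every $I\in\dy$ lies in some $W'$, so
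Proposition \ref{bernstein} and Theorem \ref{main} give the second.

Finally, $L_j/\sqrt{\Delta_j}$ and $\sqrt{\Delta(I)}/|I|$ are bounded
below. So the finiteness of $\E_s$ or $\G_{s,\sigma}$ persists when the
index $s$ is lowered, and the equivalence of (1) and (2) follows from
\eqref{sandwich}.
\end{proof}

\end{document}
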